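# Two-dimensional Euler flows with sources and sinks: measure and integrable vorticity without an energy estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the 2D Euler equations in a bounded domain with prescribed normal velocity and prescribed entering vorticity. We construct global vanishing viscosity solutions when the initial vorticity is any finite measure with nonnegative singular part. No energy bound is assumed, and vortex sheets and point vortices may coexist. The key fact is that the diagonal defect measure created by Dirac masses always vanishes. This also applies in the whole plane. For $L^1$ data we prove that the vorticity and its outgoing flux converge strongly, and that the limit is a renormalized solution with the pointwise inflow condition.

## 1. Known results and what is new

The through-flow problem goes back to Yudovich [Y]. Mamontov and Uvarovskaya [MU] solved it for vorticity in $L^p$, $p>4/3$. The best existence theorem I know is that of Bravin and Sueur [BS]: for $L^p$ data there are vanishing viscosity limits which are

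1. distributional solutions if $p>4/3$;
2. renormalized solutions if $p>1$;
3. solutions of a symmetrized equation if $p=1$.

They point out two limitations. The third result is partial, because the symmetrized equation sees only the total flux of entering vorticity. Measures are excluded, because Delort's argument needs an energy estimate to rule out Dirac masses, and none is available. The later work on this model known to me concerns uniqueness for bounded vorticity [NS], and moving domains or point sources [Br].

More is known without through-flow. In the plane, vanishing viscosity limits with $L^1$ data are renormalized [CNSS]; see [CCS, NSW] for strong convergence. Measures in $H^{-1}$ with nonnegative singular part are treated in [D, VW, S, ILNS]. Li [L] recently removed the sign condition in the plane by convex integration, still assuming $H^{-1}$. For general nonnegative measures, Poupaud [P] obtained solutions of an equation containing an additional unknown defect measure. Particular configurations containing point vortices are treated in [M].

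To my knowledge the following results are new.

* **Theorem A** extends the existence theorem of [BS] to all finite initial measures with nonnegative singular part.
* **Theorem B** extends renormalization and strong convergence to $p=1$, which removes the loss of boundary information.
* **Theorem C and Corollary D** show that Poupaud's defect vanishes. In the symmetrized formulation, Delort's theorem therefore holds without the $H^{-1}$ hypothesis.

One limitation remains. For large singular data I do not exclude that a source absorbs some singular vorticity. The same possibility is left open at an impermeable wall for Delort's solutions [ILNS]. Theorem A(d) excludes it when the inflow is strong enough.

## 2. Statements

### Setting

Let $F\subset\mathbb R^2$ be a smooth bounded connected domain with boundary $\Gamma=\Gamma_0\cup\dots\cup\Gamma_N$, where $\Gamma_0$ is the outer component. Let $\mathbf n$ be the outward normal and $d=\operatorname{dist}(\cdot,\Gamma)$. Circulations are measured along $\mathbf n^\perp$.

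Fix $T<\infty$; a diagonal argument then gives solutions on $[0,\infty)$. Put $Q=(0,T)\times F$, $\Sigma_t=(0,t)\times\Gamma$ and $\Sigma=\Sigma_T$. The normal velocity satisfies, for some $q\in(1,\infty)$,
$$g\in L^1(0,T;W^{1-1/q,q}(\Gamma)),\qquad \int_\Gamma g=0 .$$
Write $a=\max(-g,0)$ and $b=\max(g,0)$. Unlike [BS], we impose no sign condition on $g$.

Let $G$ be the Dirichlet Green function, $\Delta_xG=\delta_y$. We use the classical bounds
$$|\nabla_x^jG(x,y)|\le C|x-y|^{-j}\quad(j=1,2),\qquad |G(x,y)|\le C\frac{d(y)}{|x-y|}. \tag{1}$$
Write
$$K=\nabla_x^\perp G=K_0(x-y)+R(x,y),\qquad K_0(z)=\frac{z^\perp}{2\pi|z|^2},\qquad K_0(0):=0 .$$
The kernel $R$ is smooth on $F\times\overline F$, and $K(x,y)=0$ for $x\in F$, $y\in\Gamma$.

The velocity with vorticity $\omega\in\mathcal M(F)=C_0(F)'$, normal component $g$ and circulations $C_1,\dots,C_N$ is
$$v=U+K[\omega],\qquad U=v_g+\sum_{i=1}^N\big(C_i-\langle\omega,w_i\rangle\big)X_i . \tag{2}$$
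Here $v_g\in W^{1,q}(F)$ is the harmonic gradient with normal component $g$. The function $w_i$ is harmonic and equals $\delta_{ij}$ on $\Gamma_j$. The field $X_i$ is divergence free, curl free and tangent to $\Gamma$, with circulation $\delta_{ij}$ on $\Gamma_j$ for $j\geq1$.

The Delort–Schochet form of the nonlinear term is
$$\mathcal N_\varphi(\omega,U)=\langle\omega,U\cdot\nabla\varphi\rangle+\iint H_\varphi\,d\omega\,d\omega,$$
$$H_\varphi(x,y)=\tfrac12\big(\nabla\varphi(x)\cdot K(x,y)+\nabla\varphi(y)\cdot K(y,x)\big).$$
It equals $\int\omega v\cdot\nabla\varphi$ when $\omega\in L^2$. For sums of Dirac masses, the convention $K_0(0)=0$ gives the usual point vortex dynamics.

Let $\mathcal T$ be the set of $\varphi\in C^\infty(\overline F)$ whose gradient has compact support in $F$. For such $\varphi$, the kernel $H_\varphi$ is bounded. It is also bounded off the diagonal for every smooth $\varphi$ that is constant on each $\Gamma_i$ ([BS, Lemma 1]; see also [ILNS]).

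A bounded pair $(\rho,\rho^-)$ is a *weak solution* of the transport problem with velocity $v$ and bounded data $(\rho_0,\rho^+)$ if
$$\int_Q\rho(\partial_t\varphi+v\cdot\nabla\varphi)+\int_F\rho_0\varphi(0)=\int_\Sigma(b\rho^--a\rho^+)\varphi \tag{3}$$
for all $\varphi\in C_c^\infty([0,T)\times\overline F)$. A pair, possibly unbounded, is a *renormalized solution* if $(\beta(\rho),\beta(\rho^-))$ is a weak solution with data $(\beta(\rho_0),\beta(\rho^+))$ for every $\beta\in C_b^1(\mathbb R)$.

### Data and approximation

The data are initial circulations $C_i^0$, an entering vorticity $\omega^+\in L^1(\Sigma,a)$, taken to be $0$ where $a=0$, and
$$\omega_0=f_0+\mu_0,\qquad f_0\in L^1(F),\qquad 0\le\mu_0\in\mathcal M(F).$$

Let $\nu_n\to0$ with $0<\nu_n\le1$. Choose smooth $g^n$ of mean zero with $g^n\to g$ in $L^1(0,T;W^{1-1/q,q})$, and let $a^n,b^n$ be their negative and positive parts. Choose bounded $f_0^n$, $\omega^{+,n}$ and $\mu_0^n\ge0$ such that
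$$f_0^n\to f_0\ \text{in }L^1(F),\qquad a^n\omega^{+,n}\to a\omega^+\ \text{in }L^1(\Sigma),\qquad \mu_0^n\rightharpoonup\mu_0\ \text{against }C(\overline F).$$
Such sequences exist by truncation and mollification.

We use the viscous scheme of [Bo, BS]:
$$\partial_t\omega^n+v^n\cdot\nabla\omega^n=\nu_n\Delta\omega^n,\qquad \nu_n\partial_{\mathbf n}\omega^n=-a^n(\omega^n-\omega^{+,n}),\qquad \omega_0^n=f_0^n+\mu_0^n . \tag{4}$$
The velocity $v^n=U^n+K[\omega^n]$ is given by (2), with $g^n$ and the circulations $C_i^0-J_i^n$, where
$$J_i^n(t)=\int_0^t\!\!\int_{\Gamma_i}(b^n\omega^n-a^n\omega^{+,n}).$$
Solutions exist by Lemma 1 below.

### Results

**Theorem A (measure data).** *Along a subsequence, $\omega^n_t\to\omega_t$ weakly-$\ast$ in $\mathcal M(F)$, uniformly in $t$, and $v^n\to v$ in $L^1(Q)$. There are a decomposition $\omega_t=f_t+\mu_t$, a function $f^-\in L^1(\Sigma,b)$ and functions $m_i(t)\ge0$ with the following properties. Put*
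$$J_i(t)=\int_0^t\!\!\int_{\Gamma_i}(bf^--a\omega^+)+m_i(t).$$

*(a) The field $v$ is given by (2) with $C_i=C_i^0-J_i$. For all $\varphi\in\mathcal T$ and $t\in[0,T]$,*
$$\langle\omega_t-\omega_0,\varphi\rangle+\sum_{i=0}^N\varphi|_{\Gamma_i}J_i(t)=\int_0^t\mathcal N_\varphi(\omega_s,U_s)\,ds . \tag{5}$$

*(b) The pair $(f,f^-)$ is the limit in $L^\infty(0,T;L^1(F))\times L^1(\Sigma,b)$ of weak solutions of (3) whose data are the truncations of $(f_0,\omega^+)$. If $f_0$ and $\omega^+$ are bounded, it is itself a weak solution.*

*(c) We have $\mu_t\ge0$ and $\mu_t(F)+\sum_im_i(t)=\mu_0(F)$.*

*(d) Suppose also that $q>2$, $g\in L^\infty(0,T;W^{1-1/q,q})$, and $g\le-g_*<0$ on some $\Gamma_i$. Suppose that $f_0^n$ and $\omega^{+,n}$ are uniformly bounded. There are $c=c(F)>0$ and $\delta_0>0$, independent of $\mu_0$, with the following property. If*
$$0<\delta\le\delta_0,\qquad \operatorname{dist}(\operatorname{supp}\mu_0,\Gamma_i)\ge\delta,\qquad \mu_0(F)\le\min(1,cg_*\delta),$$
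*then $m_i\equiv0$, and $\mu_t$ vanishes at distance less than $\delta/2$ from $\Gamma_i$ for all $t$.*

Thus $m_i(t)$ is the part of $\mu_0$ which has left through $\Gamma_i$ or lies on it at time $t$.

**Theorem B (integrable data).** *Let $\mu_0=0$ and put $\omega^-=f^-$. Then $\mu=0$, $m_i=0$, and along the same subsequence*
$$\omega^n\to\omega\ \text{ in }C([0,T];L^1(F)),\qquad b^n\omega^n\to b\omega^-\ \text{ in }L^1(\Sigma).$$
*The pair $(\omega,\omega^-)$ is the unique renormalized solution of the transport problem with velocity $v$ and data $(\omega_0,\omega^+)$. For every $t$ and every Borel $\beta\ge0$,*
$$\int_F\beta(\omega_t)+\int_{\Sigma_t}b\,\beta(\omega^-)=\int_F\beta(\omega_0)+\int_{\Sigma_t}a\,\beta(\omega^+). \tag{6}$$
*If $q>2$, then (5) holds for every smooth $\varphi$ that is constant on each $\Gamma_i$.*

Theorem B contains the three existence statements of [BS]. Identity (6) propagates $L^p$ bounds. If $p,q\ge4/3$, then $v\omega\in L^1(Q)$, and letting $\beta$ tend to the identity gives a distributional solution. The last assertion is their symmetrized formulation, whose proof in [BS] also uses $q>2$.

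**Theorem C (no diagonal defect).** *Let $O=F$, or let $O=\mathbb R^2$ with $R=0$. Let $f^n,\mu^n:[0,T]\to\mathcal M(O)$ be weakly-$\ast$ continuous and uniformly bounded. Suppose that they converge weakly-$\ast$, uniformly in $t$, to $f$ and $\mu$. Assume that $\mu^n\ge0$ and*
$$\lim_{r\to0}\ \limsup_{n\to\infty}\ \sup_{t,x}|f_t^n|(B_r(x))=0. \tag{7}$$
*Let $U^n\to U$ in $L^1(0,T;C(O'))$ for every compact $O'\subset O$. Put $\omega^n=f^n+\mu^n$ and $\omega=f+\mu$, and assume that*
$$\langle\omega_t^n-\omega_0^n,\varphi\rangle-\int_0^t\mathcal N_\varphi(\omega^n,U^n)\,ds\to0\qquad\text{for all }t\text{ and all }\varphi\in C_c^\infty(O).$$
*Then $\int_0^t\mathcal N_\varphi(\omega^n,U^n)\,ds\to\int_0^t\mathcal N_\varphi(\omega,U)\,ds$ for every $t$ and every smooth $\varphi$ with $\nabla\varphi$ compactly supported in $O$.*

**Corollary D (the plane).** *Let $\omega_0$ be a finite measure on $\mathbb R^2$ with nonnegative singular part. There is a bounded weakly-$\ast$ continuous path $(\omega_t)_{t\ge0}$ such that, for all $\varphi\in C_c^\infty(\mathbb R^2)$,*
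$$\langle\omega_t-\omega_0,\varphi\rangle=\frac12\int_0^t\!\iint_{x\ne y}K_0(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\,d\omega_s\,d\omega_s\,ds .$$
*Such a path can be obtained as a limit of smooth Euler solutions, or of smooth Navier–Stokes solutions with vanishing viscosity.*

## 3. Proof of Theorem C

We allow Dirac masses to form. A defect carried by one of them would change its second moments at a nonzero rate, which is impossible for a point mass. Step 1 is essentially Poupaud's construction [P]. For the Keller–Segel system, [DS] identified the analogous defect under a smooth ansatz for the atoms. Steps 2–4 need no regularity of the atoms.

**Step 1: the defect.** Put
$$E(z)=\frac{z^\perp\otimes z+z\otimes z^\perp}{8\pi|z|^2},\qquad E(0)=0 .$$
The part of $H_\varphi$ coming from $K_0$ is
$$H^0_\varphi(x,y)=\tfrac12K_0(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))=E(x-y):\nabla^2\varphi(x)+O(|x-y|).$$
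Hence, if $\vartheta\in C_c(O)$ equals $1$ near $\operatorname{supp}\nabla\varphi$, then
$$H_\varphi(x,y)-\vartheta(y)\,E(x-y):\nabla^2\varphi(x)\in C_0(O\times O). \tag{8}$$

Along a subsequence, the measures $E(x-y)\,\omega_t^n\otimes\omega_t^n\,dt$ converge weakly-$\ast$ to a measure $\Lambda$. Off the diagonal $\{x=y\}$, it equals $E(x-y)\,\omega_t\otimes\omega_t\,dt$.

By (7), the terms containing a factor $f^n$ give arbitrarily small mass to $\{|x-y|<r\}$ as $n\to\infty$ and then $r\to0$. Since $\mu^n\ge0$, it follows that $|\Lambda|\le C\mu_t\otimes\mu_t\,dt$ on the diagonal. The diagonal part of $\Lambda$ is therefore $A\,\Pi$, where
$$\Pi=\sum_x\mu_t(\{x\})^2\,\delta_x\,dt$$
and $A(t,x)$ is a bounded Borel field of symmetric matrices. By (8),
$$\int_0^t\mathcal N_\varphi(\omega^n,U^n)\,ds\to\int_0^t\big(\mathcal N_\varphi(\omega,U)+\mathcal D_s(\varphi)\big)ds,$$
where
$$\mathcal D_s(\varphi)=\sum_x\mu_s(\{x\})^2A(s,x):\nabla^2\varphi(x).$$
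In particular, for $\varphi\in C_c^\infty(O)$ and $t_0\le t$,
$$\langle\omega_t-\omega_{t_0},\varphi\rangle=\int_{t_0}^t\big(\mathcal N_\varphi(\omega,U)+\mathcal D_s(\varphi)\big)ds . \tag{9}$$
It suffices to prove that $A=0$ $\Pi$-almost everywhere; the limit is then independent of the subsequence. Suppose this is false.

**Step 2: following one atom.** The map $(t,x)\mapsto\mu_t(\{x\})$ is upper semicontinuous, and $(t,x)\mapsto\mu_t(B_r(x))$ is lower semicontinuous. So both are Borel. For a rational open ball $B\Subset O$, let
$$\mathcal A_B=\{(t,x)\in(0,T)\times B:\ \mu_t(\{x\})>\tfrac12\mu_t(B),\ A(t,x)\ne0\}.$$
These countably many sets cover $\{A\ne0\}$ up to a $\Pi$-null set. Fix $B$ with $\Pi(\mathcal A_B)>0$. Each time slice of $\mathcal A_B$ has at most one point.

By the theorems of Lusin and Egorov, $\mathcal A_B$ contains a compact set of positive $\Pi$-measure on which $A$ and $\mu_t(\{x\})$ are continuous, and on which $\mu_t(B_r(x)\setminus\{x\})\to0$ uniformly as $r\to0$.

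This compact set is the graph of a continuous map $t\mapsto x(t)$ on a compact set $I$. We have $|I|>0$, because the time marginal of $\Pi$ is at most $C\,dt$. Put $\gamma(t)=\mu_t(\{x(t)\})>0$. By (7), $\omega_t(\{x(t)\})=\gamma(t)$, and
$$\eta(r):=\sup_{t\in I}\,(|f_t|+\mu_t)\big(B_r(x(t))\setminus\{x(t)\}\big)\to0\qquad(r\to0).$$

Choose a density point $t_0\in I$ which is also a Lebesgue point of $\lambda(s)=1+\|U_s\|_{L^\infty(B)}$. Write $x_0=x(t_0)$, $\gamma_0=\gamma(t_0)$ and $A_0=A(t_0,x_0)\ne0$.

**Step 3: parabolic rescaling.** Fix $\Phi\in C_c^\infty(\mathbb R^2)$ and set
$$\varphi_\delta(x)=\Phi\Big(\frac{x-x_0}\delta\Big),\qquad y_\delta(t)=\frac{x(t)-x_0}{\delta},\qquad I_\delta=I\cap[t_0,t_0+\delta^2].$$
We claim that, uniformly for $t\in I_\delta$ as $\delta\to0$,
$$\Phi(y_\delta(t))-\Phi(0)=\frac{\gamma_0}{\delta^2}\int_{I\cap[t_0,t]}A_0:\nabla^2\Phi(y_\delta(s))\,ds+o(1). \tag{10}$$

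Insert $\varphi_\delta$ in (9). The terms containing $U$ or $R$ contribute at most $C\delta^{-1}\int_{t_0}^{t_0+\delta^2}\lambda=O(\delta)$. The other integrands are $O(\delta^{-2})$. Since $t_0$ is a density point, the times outside $I$ contribute $o(1)$.

Fix $r>0$. For small $\delta$ and all $s\in I_\delta$, the support of $\varphi_\delta$ lies in $B_{r/2}(x(s))$. Therefore
$$\langle\omega_s,\varphi_\delta\rangle=\gamma(s)\Phi(y_\delta(s))+O(\eta(r)),$$
$$\delta^2\mathcal D_s(\varphi_\delta)=\gamma(s)^2A(s,x(s)):\nabla^2\Phi(y_\delta(s))+O(\eta(r)).$$

The kernel $H^0_{\varphi_\delta}$ vanishes on the diagonal, and also when neither point lies in $\operatorname{supp}\varphi_\delta$. Moreover
$$\delta^2|H^0_{\varphi_\delta}(x,y)|\le C\min\big(1,\delta/|x-y|\big).$$
Pairs of distinct points of $B_r(x(s))$ have $|\omega_s|\otimes|\omega_s|$-measure at most $C\eta(r)$. Every other contributing pair has $|x-y|\ge r/2$. Thus
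$$\delta^2\Big|\iint H^0_{\varphi_\delta}\,d\omega_s\,d\omega_s\Big|\le C\big(\eta(r)+\delta/r\big).$$
Let $\delta\to0$ and then $r\to0$. The continuity of $\gamma$ and $A$ along the graph gives (10).

**Step 4: three test functions.** First take $\Phi$ supported in the open unit ball $B_1$, with $\Phi(0)=1$. Choose $\kappa\in(0,1]$ with $\kappa\gamma_0\|A_0:\nabla^2\Phi\|_\infty\le\frac12$, and put $I'_\delta=I\cap[t_0,t_0+\kappa\delta^2]$. For small $\delta$, (10) gives $\Phi(y_\delta)>0$ on $I'_\delta$. Hence $y_\delta\in B_1$ there.

Next take $\Phi$ equal to a coordinate function on $B_1$. The integral in (10) vanishes for $t\in I'_\delta$, so $y_\delta\to0$ uniformly on $I'_\delta$.

Finally take $\Phi(y)=\frac12A_0y\cdot y$ on $B_1$, and $t=\max I'_\delta$. The left side of (10) tends to $0$. The right side tends to $\kappa\gamma_0|A_0|^2>0$. This is a contradiction. ∎

## 4. The viscous problem

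We solve (4), and its linear version with data $(\rho_0,\rho^+)$, in $L^2(0,T;H^1)\cap H^1(0,T;(H^1)')$. The equation is understood as
$$\langle\partial_t\rho,\varphi\rangle-\int_F\rho\,v^n\cdot\nabla\varphi+\nu_n\int_F\nabla\rho\cdot\nabla\varphi+\int_\Gamma(b^n\rho-a^n\rho^+)\varphi=0\qquad(\varphi\in H^1(F)). \tag{11}$$

**Lemma 1.** *Problem (4) has a solution with $v^n\in L^\infty(0,T;H^1)$. For this $v^n$ and any bounded data, (11) has a unique solution. For convex $\beta\in C^2$ with bounded $\beta''$, it satisfies*
$$\int_F\beta(\rho_t)+\int_{\Sigma_t}b^n\beta(\rho)+\nu_n\int_0^t\!\!\int_F\beta''(\rho)|\nabla\rho|^2\le\int_F\beta(\rho_0)+\int_{\Sigma_t}a^n\beta(\rho^+). \tag{12}$$
*It stays in any closed interval containing the values of the data. If $\|\rho_0\|_1+\|a^n\rho^+\|_1\le L$, then*
$$\|\rho_t\|_1+\|b^n\rho\|_{L^1(\Sigma_t)}\le L,\qquad \nu_n\|\nabla\rho\|_{L^1(Q)}\le C(L,F,T)\,\nu_n^{1/4}. \tag{13}$$

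*Proof.* Test (11) with $\beta'(\rho)$, and use $\operatorname{div}v^n=0$ and $v^n\cdot\mathbf n=b^n-a^n$. The boundary terms add up to
$$\int_\Gamma b^n\beta(\rho)-\int_\Gamma a^n\big(\beta(\rho)+\beta'(\rho)(\rho^+-\rho)\big).$$
Convexity gives (12). Suitable choices of $\beta$ give linear uniqueness, the maximum principle and the first bound in (13).

For existence, fix $n$ and use the Galerkin method with Neumann eigenfunctions, treating the circulations as additional unknowns. Inequality (12) with $\beta(s)=s^2$ holds for the Galerkin solutions, and bounds the vorticity in $L^\infty L^2\cap L^2H^1$. The circulations are then bounded in $H^1(0,T)$, and the velocity in $L^\infty H^1$. So the product of vorticity and velocity is bounded in $L^2(Q)$, and the time derivative in $L^2(0,T;(H^1)')$. The Aubin–Lions lemma allows passage to the limit. The linear problem is solved in the same way.

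For the gradient bound, take $\beta''(s)=(1+|s|)^{-5/4}$ with $\beta(0)=\beta'(0)=0$, so that $0\le\beta(s)\le4|s|$. Put $P=1+|\rho|$. Then (12) gives
$$\int_QP^{-5/4}|\nabla\rho|^2\le C/\nu_n .$$
Thus $P^{3/8}$ is bounded in $L^\infty L^2$, and $\|\nabla P^{3/8}\|_{L^2(Q)}^2\le C/\nu_n$. Ladyzhenskaya's inequality gives $\int_QP^{3/2}\le C/\nu_n$. Interpolating with $\int_QP\le C$ gives $\int_QP^{5/4}\le C\nu_n^{-1/2}$. By Cauchy–Schwarz, $\|\nabla\rho\|_{L^1(Q)}\le C\nu_n^{-3/4}$. ∎

## 5. Proof of Theorem A(a)–(c) and Corollary D

**Step 1: vorticity and velocity.** By (13), $\|\omega^n_t\|_1$ and $J_i^n(t)$ are uniformly bounded. For smooth $\varphi$ constant on each $\Gamma_i$, (11) and (13) give
$$\langle\omega_t^n,\varphi\rangle+\sum_i\varphi|_{\Gamma_i}J_i^n(t)=\langle\omega_0^n,\varphi\rangle+\int_0^t\mathcal N_\varphi(\omega^n,U^n)\,ds+O(\nu_n^{1/4}). \tag{14}$$
If $\varphi\in\mathcal T$, interior estimates for harmonic functions bound the integrand by $C_\varphi(1+\|g^n(s)\|_{W^{1-1/q,q}})$. This bound is equi-integrable in time. By Arzelà–Ascoli, the left side converges uniformly along a subsequence.

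Apply this to a countable subset of $C_c^\infty(F)$ that is dense in $C_0(F)$. Apply it also to nonnegative $\chi_i\in\mathcal T$ with $\chi_i=\delta_{ij}$ on $\Gamma_j$. We obtain $\omega_t$ and functions $J_i$ such that
$$\langle\omega_t^n,\varphi\rangle+\sum_i\varphi|_{\Gamma_i}J_i^n(t)\to\langle\omega_t,\varphi\rangle+\sum_i\varphi|_{\Gamma_i}J_i(t) \tag{15}$$
uniformly in $t$, for every $\varphi\in C(\overline F)$ constant on each $\Gamma_i$.

Define $U$ and $v$ by (2) with $C_i=C_i^0-J_i$. Taking $\varphi=w_i$ in (15) shows that the coefficients of the $X_i$ converge uniformly. So $U^n\to U$ in $L^1(0,T;W^{1,q})$, and in $L^1(0,T;C(O'))$ for compact $O'\subset F$.

By (1) and Vitali's theorem, $y\mapsto K(\cdot,y)$ belongs to $C_0(F;L^1(F))$. It is thus a uniform limit of finite sums of tensor products. Hence $K[\omega^n]\to K[\omega]$ in $C([0,T];L^1)$, and $v^n\to v$ in $L^1(Q)$.

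**Step 2: the integrable part.** Let $f^n$ and $\mu^n$ solve (11) with data $(f_0^n,\omega^{+,n})$ and $(\mu_0^n,0)$. By Lemma 1, $\omega^n=f^n+\mu^n$ and $\mu^n\ge0$.

Let $\rho^{n,k}$ solve (11) with the data $(f_0,\omega^+)$ truncated at $\pm k$. Then $|\rho^{n,k}|\le k$. By (13),
$$\limsup_{n\to\infty}\Big(\sup_t\|f^n_t-\rho_t^{n,k}\|_1+\|b^n(f^n-\rho^{n,k})\|_{L^1(\Sigma)}\Big)\le\varepsilon_k . \tag{16}$$
Here $\varepsilon_k\to0$, and $\varepsilon_k=0$ for large $k$ if the data are bounded.

We use the convergence of $v^n$ in $L^1(Q)$, the gradient bound in (13), and Arzelà–Ascoli. Along a diagonal subsequence, for every $k$, we get $\rho_t^{n,k}\to\rho_t^k$ weakly-$\ast$ in $L^\infty(F)$, uniformly in $t$. We may also assume that the traces converge weakly-$\ast$ in $L^\infty(\Sigma)$ to some $\rho^{k,-}$. Passing to the limit in (11) shows that $(\rho^k,\rho^{k,-})$ solves (3).

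By (16) and lower semicontinuity, these pairs form a Cauchy sequence in $L^1(F)\times L^1(\Sigma,b)$, uniformly in $t$. Call the limit $(f,f^-)$. This proves (b).

Estimate (16) has three further consequences. First, $f_t^n\rightharpoonup f_t$ in $L^1(F)$, uniformly in $t$. Second, $b^nf^n\rightharpoonup bf^-$ in $L^1(\Sigma)$. Third, (7) holds.

**Step 3: the measure part.** It follows that $\mu_t^n$ converges weakly-$\ast$, uniformly in $t$, to $\mu_t:=\omega_t-f_t\ge0$. Define $m_i$ by the formula for $J_i$ in Theorem A. By (15),
$$m_i(t)=\lim_n\Big(\langle\mu_t^n,\chi_i\rangle+\int_0^t\!\!\int_{\Gamma_i}b^n\mu^n\Big)-\langle\mu_t,\chi_i\rangle . \tag{17}$$
This is nonnegative by lower semicontinuity. Taking $\varphi=1$ in (15), and in (11) for $\mu^n$, gives (c).

**Step 4: the equation.** By (14) and Steps 1–3, Theorem C applies. Passing to the limit in (14) for $\varphi\in\mathcal T$ gives (5). ∎

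**Proof of Corollary D.** Write $\omega_0=f_0+\mu_0$ with $f_0\in L^1$ and $\mu_0\ge0$. Choose $f_0^n,\mu_0^n\in C_c^\infty$ with $f_0^n\to f_0$ in $L^1$ and $0\le\mu_0^n\rightharpoonup\mu_0$ with bounded masses. Let $\omega^n$ be the global smooth solution with datum $f_0^n+\mu_0^n$ and viscosity $\nu_n\ge0$, where $\nu_n\to0$.

The velocities are bounded in $L^\infty_tL^1_{\rm loc}$. The linear equation with these velocities satisfies the maximum principle and is an $L^1$ contraction. Split $\omega^n=f^n+\mu^n$ as in Step 2, and compare $f^n$ with solutions having fixed $C_c^\infty$ data close to $f_0$. This gives (7) and the weak-$\ast$ compactness of $f^n$, uniformly in time.

The symmetrized equation gives the same compactness for $\omega^n$. Its viscous term $\nu_n\langle\omega^n,\Delta\varphi\rangle$ tends to zero. Apply Theorem C with $U^n=0$. ∎

## 6. Transport up to the boundary when the curl is integrable

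For $L^1$ vorticity, $v$ need not lie in $W^{1,1}$ or $BV$, so the trace theory of [Bo] does not apply. We derive a replacement from the following special case of [CNSS, Theorem 1.1].

> Let $V$ be a divergence-free field on a bounded time interval, supported in a fixed ball of $\mathbb R^2$, with $V,\operatorname{curl}V\in L_t^\infty L_x^1$. A distributional solution $u\in L_t^\infty(L^1\cap L^\infty)$ of $\partial_tu+\operatorname{div}(Vu)=0$ with zero initial value is zero.

Indeed such a field equals $K_0*\operatorname{curl}V$. It lies in $L^\infty_tL^{3/2}_x$, and its gradient is a singular integral of an $L^1$ function.

The statement remains true if $V,\operatorname{curl}V\in L^1_{t,x}$. To see this, use the new time $s=\int_0^t(1+\|V\|_1+\|\operatorname{curl}V\|_1)$. It also holds backward in time.

The idea of deducing smooth approximation from two-sided uniqueness is due to Bouchut and Crippa [BC]. We need a version with measure sources.

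**Lemma 2.** *Let $V\in L^1(\mathbb R\times\mathbb R^2)$ have compact support, with $\operatorname{div}V=0$ and $\operatorname{curl}V\in L^1$. Write $Dw=\partial_tw+\operatorname{div}(Vw)$. Suppose that $w\in L^1\cap L^\infty(\mathbb R^3)$ and that $Dw$ is a finite measure. If $\beta\in C^1$ and $|\beta'|\le L$, then $|D\beta(w)|\le L|Dw|$ as measures.*

*Proof.* **Density.** For real $\varepsilon\ne0$, the space $(1+\varepsilon D)C_c^\infty(\mathbb R^3)$ is dense in $L^1$. Indeed, suppose that $\rho\in L^\infty$ annihilates it. Then $u=e^{-t/\varepsilon}\rho$ solves $Du=0$. Off the support of $V$ we have $\partial_t\rho=\rho/\varepsilon$. Since $\rho$ is bounded, it vanishes for large $|x|$, and also for large $t/\varepsilon$. Uniqueness gives $u=0$, and Hahn–Banach gives the density.

**Resolvent.** Let $\varphi\in C_c^\infty$ and $M\ge0$. Multiply $\varphi+\varepsilon D\varphi$ by $\operatorname{sgn}(\varphi)1_{\{|\varphi|>M\}}$ and integrate. This gives
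$$\|(|\varphi|-M)_+\|_1\le\|(|\varphi+\varepsilon D\varphi|-M)_+\|_1 .$$
Given $\xi\in L^1\cap L^\infty$, choose $\varphi_j\in C_c^\infty$ with $(1+\varepsilon D)\varphi_j\to\xi$ in $L^1$. The case $M=0$ shows that $\varphi_j$ converges in $L^1$ to a function $S_\varepsilon\xi$. The case $M=\|\xi\|_\infty$ gives $|S_\varepsilon\xi|\le\|\xi\|_\infty$.

For any $\eta>0$ we may also assume $|\varphi_j|\le\|\xi\|_\infty+\eta$. To arrange this, replace $\varphi_j$ by $\theta(\varphi_j)$, where $\theta$ is a smooth truncation equal to the identity on $[-\|\xi\|_\infty,\|\xi\|_\infty]$. Since $\theta'(\varphi_j)\to1$ boundedly in measure, the $L^1$ limits of $\varphi_j$ and $D\varphi_j$ do not change. In particular, $(1+\varepsilon D)S_\varepsilon\xi=\xi$ in distributions.

**Duality.** Suppose that $z\in L^1\cap L^\infty$ and that $\lambda=(1+\varepsilon D)z$ is a finite measure. Using the approximations above with $-\varepsilon$,
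$$\int z\xi=\lim_j\int z(1-\varepsilon D)\varphi_j=\lim_j\int\varphi_j\,d\lambda\le(\|\xi\|_\infty+\eta)\|\lambda\|.$$
Hence $\|z\|_1\le\|\lambda\|$.

**Conclusion.** Take $\varepsilon>0$ and $z=w-S_\varepsilon w$, for which $\lambda=\varepsilon Dw$. We get
$$\|w-S_\varepsilon w\|_1\le\varepsilon\|Dw\|,\qquad \|DS_\varepsilon w\|_1=\|z\|_1/\varepsilon\le\|Dw\|.$$
A diagonal choice gives uniformly bounded $\varphi_j\in C_c^\infty$ with $\varphi_j\to w$ in $L^1$ and $\limsup\|D\varphi_j\|_1\le\|Dw\|$.

Any weak-$\ast$ limit of $|D\varphi_j|$ dominates $|Dw|$ and has no larger mass, so it equals $|Dw|$. Now pass to the limit in $|D\beta(\varphi_j)|\le L|D\varphi_j|$. ∎

**Lemma 3.** *Let $v=U+K[\omega]$, where $U\in L^1(0,T;W^{1,q}(F))$ is divergence free and $\omega\in L^1(Q)$. Every point of $\overline F$ has a neighbourhood $B$ such that $v$ agrees on $(0,T)\times(B\cap F)$ with a field $V$ as in Lemma 2.*

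*Proof.* Choose $B$ so that $B\cap F$ is Lipschitz and simply connected. There $U$ has a stream function in $L^1(0,T;W^{2,q})$. Extend it by a Sobolev extension operator with fixed compact support.

To extend $K[\omega]$, we construct extensions $\tilde G(\cdot,y)$ of $G(\cdot,y)$, with a fixed compact support, such that
$$\|\tilde G(\cdot,y)\|_{W^{1,1}}+\|\Delta\tilde G(\cdot,y)-\delta_y\|_{L^1}\le C\qquad(y\in F). \tag{18}$$
Then $\nabla^\perp\int\tilde G(\cdot,y)\omega(t,y)\,dy$ is the required extension. Outside $0<t<T$ we set $V=0$.

Let $\zeta$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For fixed $y$, put
$$G^\flat(x)=\big(1-\zeta(|x-y|/d(y))\big)G(x,y).$$
By (1), $|\nabla^jG^\flat|\le C|x-y|^{-j}$ for $j=0,1,2$. The function $\Delta G^\flat$ is supported where $d(y)/4\le|x-y|\le d(y)/2$, so $\|\Delta G^\flat\|_1\le C$. On the support of $G^\flat$ we have $d(x)\le5|x-y|$.

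Let $\sigma$ be the normal reflection across $\Gamma$, defined in a collar. Its differential is orthogonal on $\Gamma$. Hence
$$|\Delta(G^\flat\circ\sigma)|\le\big(|\Delta G^\flat|+Cd\,|\nabla^2G^\flat|+C|\nabla G^\flat|\big)\circ\sigma\le\big(|\Delta G^\flat|+C|\cdot-y|^{-1}\big)\circ\sigma .$$
The right side is bounded in $L^1$, uniformly in $y$.

Outside $F$, set $\tilde G=-\chi\,G^\flat\circ\sigma$, where $\chi$ is a fixed cutoff supported in the collar and equal to $1$ near $\Gamma$. Since $G^\flat=G$ near $\Gamma$ and $G=0$ on $\Gamma$, the extension is $C^1$ across $\Gamma$. This proves (18). ∎

**Proposition 4.** *Let $v$ be as in Lemma 3, with $U\cdot\mathbf n=g$. Every bounded weak solution of (3) is renormalized and has $\rho\in C([0,T];L^2(F))$. For every $t$ and every $\beta\in C^1$,*
$$\int_F\beta(\rho_t)+\int_{\Sigma_t}b\,\beta(\rho^-)=\int_F\beta(\rho_0)+\int_{\Sigma_t}a\,\beta(\rho^+). \tag{19}$$
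*In particular, bounded weak solutions are unique.*

*Proof.* By (3), $\rho$ has a weakly-$\ast$ continuous representative. Fix $t\in(0,T]$ and put $Z=(0,t)\times F$.

Let $\mathfrak s$ be the signed measure on $\partial Z$ with density $1$ on the top, $-1$ on the bottom and $g$ on the side. Let $\tau$ equal $\rho_t$ on the top, $\rho_0$ on the bottom, $\rho^-$ where $g>0$, and $\rho^+$ where $g<0$. With $D=\partial_t+\operatorname{div}(v\,\cdot)$, equation (3) and the divergence theorem give
$$D(\rho1_Z)=-\tau\mathfrak s,\qquad D1_Z=-\mathfrak s\qquad\text{in }\mathbb R^3.$$

Since the solution is bounded, we may assume $|\beta'|\le L$. For $c\in\mathbb R$, consider $w=(\rho-c)1_Z$ and the function $\beta(\cdot+c)-\beta(c)$. Near any point of $\overline Z$, multiply $w$ by a cutoff equal to $1$ near that point, and apply Lemma 2 with the field from Lemma 3. This yields, locally and therefore globally,
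$$\big|D(\beta(\rho)1_Z)+\beta(c)\mathfrak s\big|\le L\,|\tau-c|\,|\mathfrak s| .$$

Thus $D(\beta(\rho)1_Z)=-\theta\mathfrak s$ for a bounded function $\theta$. Moreover $|\theta-\beta(c)|\le L|\tau-c|$ holds $|\mathfrak s|$-almost everywhere, simultaneously for all rational $c$. Letting $c\to\tau$ pointwise gives $\theta=\beta(\tau)$.

For $t=T$ this is the renormalization property. Testing with a function equal to $1$ near $\overline Z$ gives (19). With $\beta(s)=s^2$, (19) shows that $\|\rho_t\|_2$ is continuous, so $\rho$ is strongly continuous. Applied to a difference of two solutions, it gives uniqueness. ∎

## 7. Proof of Theorem B

By Theorem A(c), $\mu=0$ and $m_i=0$. So $\omega=f\in L^1(Q)$, and Proposition 4 applies to $v$. We now upgrade weak convergence by comparing norms, as in the DiPerna–Lions theory (compare [NSW]).

Fix $k$ and let $t_n\to t$. Since $\sqrt{b^n}\to\sqrt b$ in $L^2(\Sigma)$,
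$$\big(\rho^{n,k}_{t_n},\ \sqrt{b^n}\,\rho^{n,k}1_{\Sigma_{t_n}}\big)\rightharpoonup\big(\rho_t^k,\ \sqrt b\,\rho^{k,-}1_{\Sigma_t}\big)\qquad\text{in }L^2(F)\times L^2(\Sigma).$$
Compare (12) and (19) with $\beta(s)=s^2$. The upper limit of the norms on the left is at most the norm on the right, so the convergence is strong.

The sequence $t_n$ was arbitrary, and $\rho^k\in C([0,T];L^2)$. Hence
$$\rho^{n,k}\to\rho^k\ \text{ in }C([0,T];L^2),\qquad b^n\rho^{n,k}\to b\rho^{k,-}\ \text{ in }L^1(\Sigma).$$
By (16), $f^n\to f$ in $C([0,T];L^1)$ and $b^nf^n\to bf^-$ in $L^1(\Sigma)$. Since $\|\mu_0^n\|_1\to0$, (13) shows that $\mu^n$ and $b^n\mu^n$ tend to zero in the same norms. This proves the strong convergence.

Each $(\rho^k,\rho^{k,-})$ is renormalized. Letting $k\to\infty$ shows that $(\omega,\omega^-)$ is renormalized and satisfies (6) for $\beta\in C_b^1$. This says that two finite push-forward measures on $\mathbb R$ coincide, so (6) holds for all Borel $\beta\ge0$.

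Uniqueness for the given $v$ follows from Proposition 4, applied to $\arctan$ of two renormalized solutions.

Finally, if $q>2$, then $U^n\to U$ in $L^1(0,T;L^\infty(F))$. For smooth $\varphi$ constant on each $\Gamma_i$, the kernel $H_\varphi$ is bounded off the diagonal. The strong convergence therefore allows passage to the limit in (14). ∎

## 8. Proof of Theorem A(d)

We use an iteration of De Giorgi type. Fix $\ell\in C^\infty(\overline F)$, constant on each boundary component, and $\delta_1=\delta_1(F)\le1$. We require that $\ell=\operatorname{dist}(\cdot,\Gamma_i)$ where this distance is at most $\delta_1$, and that $\ell>\delta_1$ elsewhere. Below, constants $C$ in the iteration depend only on $F$.

Write
$$v^n=u^n+v_{g^n-g}+K[\mu^n].$$
The middle term tends to $0$ in $L^1(0,T;L^\infty)$. The functions $f^n$ are uniformly bounded, so for large $n$ the fields $u^n$ are uniformly Hölder continuous in space. This bound does not depend on $\mu_0$, because $\mu_0(F)\le1$. On $\Gamma_i$ we have $u^n\cdot\nabla\ell=-g\ge g_*$. Choose $\delta_0\le\delta_1$ such that
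$$u^n\cdot\nabla\ell\ge g_*/2\qquad\text{on }\{\ell<\delta_0\}.$$

Let $M=\mu_0(F)$, $z_{-1}=\infty$, and $z_k=\frac\delta2(1+2^{-k})$ for $k\ge0$. Put
$$M_k=\limsup_n\ \sup_t\ \mu_t^n(\{\ell<z_k\})\le M .$$
We prove by induction that $M_j\le4^{1-j}M$. This holds for $j\le1$. Assume it for all $j\le k$, where $k\ge1$.

Put $p=(z_k-\ell)_+$ and $h=p^2/2$. Then
$$H_h(x,y)=-p(x)H_\ell(x,y)+\tfrac12\big(p(x)-p(y)\big)\nabla\ell(y)\cdot K(y,x).$$
The first term is bounded by $Cp(x)$. The second is bounded by $C|p(x)-p(y)|/|x-y|$. To estimate this symmetric quotient, we may assume that $\ell(x)\le\ell(y)$ and $\ell(x)<z_k$.

* If $\ell(y)<z_{k-1}$, the quotient is at most $C$.
* If $z_j\le\ell(y)<z_{j-1}$ with $0\le j\le k-1$, it is at most $C2^j\delta^{-1}p(x)$.

The induction hypothesis gives $\sum_{j=0}^{k-1}2^jM_{j-1}\le32M$. Hence, uniformly in $t$,
$$\iint|H_h|\,d\mu^n\,d\mu^n\le CM_{k-1}M_k+\frac{CM}\delta\langle\mu^n,p\rangle+o(1).$$

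Choose $c$ so that $CM/\delta\le g_*/4$, and test (11) for $\mu^n$ with $h$. The boundary term has a favourable sign, and $p\ge2h/\delta$. So $Y_n=\langle\mu^n,h\rangle$ satisfies
$$Y_n'+\frac{g_*}{2\delta}Y_n\le CM_{k-1}M_k+e_n,\qquad \|e_n\|_{L^1(0,T)}\to0,\qquad Y_n(0)\to0 .$$
Thus $\limsup_n\sup_tY_n\le C\delta M_{k-1}M_k/g_*$. On $\{\ell<z_{k+1}\}$ we have $h\ge\frac12\delta^24^{-k-2}$. Therefore
$$M_{k+1}\le\frac{C4^kM_{k-1}M_k}{g_*\delta}\le64\,Cc\,4^{-k}M\le4^{-k}M$$
for $c$ small enough. This completes the induction.

It follows that $\sup_t\mu_t^n(\{\ell<\delta/2\})\to0$, so $\mu_t$ vanishes on $\{\ell<\delta/2\}$.

Finally, choose $\chi_i$ in (17) supported in this set, and test (11) for $\mu^n$ with $\chi_i$. The kernel $H_{\chi_i}$ is bounded, and it vanishes unless one of its arguments lies in $\operatorname{supp}\chi_i$. So the initial, transport and viscous terms all tend to zero. Formula (17) gives $m_i\equiv0$. ∎
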